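# Sampling and counting perfect matchings in dense hypergraphs down to the fractional threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact polynomial-time sampler and a fully polynomial randomized approximation scheme (FPRAS) for the perfect matchings of a $k$-uniform hypergraph with minimum codegree at least $\delta n$, for every fixed $\delta>1/k$. For $k\ge3$ and $\delta<1/k$, even deciding existence is NP-hard. The algorithms extend to $F$-factors for every fixed hypergraph $F$ and every type of minimum degree, above the threshold for fractional tilings. Above the threshold for genuine factors, we also determine their number up to a constant factor. For hypergraph matchings, the previous error factor was $\exp(o(n))$.

The method comes from the sampler of Lee, Sandhu and Shi for the Sherrington–Kirkpatrick model [LSS26]. A localization process is driven by a computable proxy for the free energy, and its bias is removed by Jarzynski weights and rejection. The proxy has to be regular only on a safe set that the process rarely leaves. Our proxy is the entropy of the best fractional tiling.

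## 1. Introduction

Fix integers $1\le d<\ell\le k$ and an $\ell$-uniform hypergraph ($\ell$-graph) $F$ on $k$ vertices. Let $G$ be an $\ell$-graph on a set $V$ of $n$ vertices, where $k\mid n$. A *tiling* is a set of vertex-disjoint copies of $F$ in $G$, and an *$F$-factor* is a tiling that covers $V$. We study the uniform measure on $F$-factors,
$$\mu_G(M)=\frac1{Z(G)},\qquad Z(G):=\#\{F\text{-factors of }G\}.$$
When $F$ is a single edge, these are the perfect matchings of $G$.

Call $U\subseteq V$ *$\delta$-dense* if every $d$-subset of $U$ lies in at least $\delta\binom{|U|-d}{\ell-d}$ edges of $G[U]$. Call $G$ $\delta$-dense if $V$ is. A *perfect fractional tiling* gives weights $x_e\ge0$ to the copies $e$ of $F$ so that the total weight at each vertex is $1$. There are two natural thresholds.

- The *fractional threshold* $\delta^*$ is the infimum of the $\delta$ such that all large $\delta$-dense $\ell$-graphs have a perfect fractional tiling.
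- The *Dirac threshold* $\delta^{\mathrm D}$ is defined in the same way for $F$-factors, with the number of vertices divisible by $k$.

Averaging factors of subsets that omit fewer than $k$ vertices shows that $\delta^*\le\delta^{\mathrm D}$. For perfect matchings and codegree ($\ell=k$, $d=k-1$), we have $\delta^*=1/k$ [RRS06] and $\delta^{\mathrm D}=1/2$ [RRS09].

Sampling perfect matchings of dense graphs was one of the first successes of the Markov chain method [Bro86, JS89]. For dense $k$-graphs with $k\ge3$, the decision problem is now understood [KKM15, Han17]. To our knowledge, efficient sampling and approximate counting have remained open, even just above the Dirac threshold. We solve both problems throughout the range $\delta>\delta^*$.

**Theorem 1.1.** *Fix $\delta>\delta^*$. There are randomized algorithms that, given a $\delta$-dense $G$, do the following.*

1. *If $Z(G)>0$, output an exact sample from $\mu_G$ in expected time $\mathrm{poly}(n)$.*
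2. *Given $\xi\in(0,1)$, output a number in $[(1-\xi)Z(G),(1+\xi)Z(G)]$ with probability at least $3/4$, in time $\mathrm{poly}(n,1/\xi)$.*

The analysis also estimates $Z(G)$. With the maximum taken over perfect fractional tilings, put
$$\mathcal F(V):=\max_x\sum_e x_e\log\frac1{x_e}-\Big(1-\frac1k\Big)n. \tag{1.1}$$

**Theorem 1.2.** *Fix $\delta>\delta^*$. There is a constant $C$ such that, for large $n$, every $\delta$-dense $G$ with $Z(G)>0$ satisfies*
$$n^{-C}\exp\mathcal F(V)\le Z(G)\le C\exp\mathcal F(V).$$
*If $\delta>\delta^{\mathrm D}$, then also $Z(G)\ge C^{-1}\exp\mathcal F(V)$.*

**Corollary 1.3.** *For $k\ge3$, there are an exact polynomial-time sampler and an FPRAS for*

- *perfect matchings in $k$-graphs of minimum codegree at least $\delta n$, when $\delta>1/k$;*
- *$K_k$-factors in graphs of minimum degree at least $\delta n$, when $\delta>1-1/k$.*

*Unless $\mathsf{NP}=\mathsf{RP}$, neither problem has an FPRAS when $\delta$ is strictly below the stated constant.*

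The bounds on $\delta^*$ needed here are those of [RRS06] and the Hajnal–Szemerédi theorem [HS70]. Below these constants, existence is NP-complete by [Szy13] and [KO06] respectively. We do not treat $\delta=\delta^*$, and the exponent in the running time depends on $F$, $d$ and $\delta$.

### 1.1 Technical overview

The sampler of [DLSS26] simulates stochastic localization with the TAP free energy in place of the true one, and then corrects the error by rejection on path space. The insight of [LSS26] is that this needs no global regularity. It is enough to control the proxy near the likely trajectories, and to discard runs that leave this region.

That relaxation is essential here. After some copies of $F$ are removed, the remaining hypergraph can be arbitrary, and no efficient proxy should be accurate on all of them. Two new ingredients make the scheme work.

1. On dense sets, the proxy predicts its own change under a deletion to within $O(1/m)$, where $m$ vertices remain. An exact trace identity reduces the *mean* error to $O(m^{-3/2})$, which is summable (§4).
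2. Between the two thresholds, divisibility obstructions can block the end of a run. We show that, if any factor exists, they cost only a polynomial factor (§6).

***Algorithm.*** The algorithm never has to detect these obstructions.

> **Algorithm 1** (informal)
> 1. Set $U=V$.
> 2. While $U$ is larger than a constant, draw a copy of $F$ from the maximum-entropy fractional tiling of $U$ and delete it. Restart if $U$ is no longer dense.
> 3. Draw a factor of the remainder by brute force.
> 4. Accept with probability proportional to the Jarzynski weight of the run. Otherwise restart.

***Analysis.*** The first step is an identity showing that the weighted output is uniform (§3). The second bounds the weights, using strong convexity of the dual scaling problem on dense sets (§4). The third shows that both the ideal and the algorithmic process stay dense with constant probability (§5). The last step bounds the acceptance probability from below, using an absorbing block of constant size whose vertices are labelled by a finite group (§6).

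### 1.2 Related work

***Existence and decision.*** Keevash, Knox and Mycroft [KKM15] decide the existence of a perfect matching in polynomial time at codegree $(1/k+\varepsilon)n$, and Han [Han17] reaches $n/k$. Han and Treglown [HT20] treat $F$-factors. Section 6 adapts the lattice ideas of these papers, the absorbing method [RRS09], and Lang's use of blow-ups [Lan23]. It is self-contained apart from a theorem of Erdős.

***Entropy and scaling.*** Cuckler and Kahn [CK09] proved $\log Z=\mathcal F+o(n)$ for perfect matchings in graphs of minimum degree at least $n/2$. Kwan, Safavi and Wang [KSW24] extended this to hypergraph matchings above the Dirac threshold, using a random greedy process guided by a high-entropy fractional matching. Barvinok and Samorodnitsky [BS11] used scaling to approximate the weighted count within $n^{O(1)}$ when *every* $k$-set has positive weight and the weights have bounded ratios. These last two papers are the closest to ours, and we take the proxy from them. The hypothesis of [BS11] passes to every subset of vertices. A minimum degree condition does not, which is why we need a safe set.

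***Sequential sampling with weights.*** Sequential proposals for bipartite matchings are combined with rejection in [Hub06] and with Sinkhorn scaling in [ADRS23]. Galanis and Zhang [GZ26] recently used weighted edge insertions and rejection to sample colourings of sparse random graphs.

| Work | Setting | Guarantee |
|---|---|---|
| [Bro86, JS89] | graphs, degree $\ge n/2$ | FPRAS |
| [KKM15, Han17] | $k$-graphs, codegree $\ge n/k$ | decision |
| [BS11] | positive weights of bounded ratio | count within $n^{O(1)}$ |
| [KSW24] | $k$-graphs, $\delta>\delta^{\mathrm D}$ | count within $\exp(o(n))$ |
| This work | $F$-factors, $\delta>\delta^{\mathrm D}$ | count within $O(1)$ |
| This work | $F$-factors, $\delta>\delta^*$ | FPRAS, exact sampler |

## 2. Sampling via localization and reweighting on a safe set

Fix $\delta^*<\delta_1<\delta_2<\delta_3<\delta$. If $\delta>\delta^{\mathrm D}$, take $\delta_1>\delta^{\mathrm D}$. Constants $c,C>0$ depend only on $F$, $d$ and these numbers, and may change from line to line. We assume $n$ is large, since bounded $n$ can be handled by enumeration.

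We write $H(U)$ for the set of copies of $F$ in $G[U]$, and $Z(U)$ for $Z(G[U])$. A copy also denotes its vertex set. For a function $z$ on vertices, $z(A):=\sum_{v\in A}z_v$. If $|U|=m$, then $|H(U)|\le m^k$, and any $j$ vertices lie in at most $k!\,m^{k-j}$ copies.

### 2.1 The scaling free energy and the safe set

**Definition 2.1** (Free energy). For $U\subseteq V$ and $z\in\mathbb R^U$, let
$$\Psi_U(z):=\sum_{e\in H(U)}\exp z(e)-z(U)-|U|,\qquad \mathcal F(U):=\inf_z\Psi_U(z).$$
If $z^U$ is a minimizer, put $x^U_e:=\exp z^U(e)$.

Stationarity says that $x^U$ is a perfect fractional tiling, so its total weight is $|U|/k$. For any perfect fractional tiling $x$, Gibbs' inequality gives
$$\sum_e x_e\log(1/x_e)\le\sum_e x_e\log(1/x^U_e)=-z^U(U),$$
with equality at $x=x^U$. Hence Definition 2.1 agrees with (1.1).

**Definition 2.2** (Safe set and the two processes). A set is *safe* if it is $\delta_2$-dense. Let $m_0$ be a large constant multiple of $k$, fixed in §5. Both processes start from a $\delta_3$-dense set $U_0$ with $|U_0|\ge m_0$. They delete one copy at a time from the current set $U$, as long as $|U|\ge m_0+k$.

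- The *ideal process* for a factor $M$ of $G[U_0]$ deletes a uniformly random remaining member of $M$.
- The *algorithmic process* deletes $e\in H(U)$ with probability $kx^U_e/|U|$.

A run is aborted as soon as $U$ is unsafe. Otherwise it *survives*, and its final set is denoted $U_{\rm end}$.

For $M\sim\mu_G$, the ideal process is a localization of $\mu_G$. In both processes, each step deletes any given vertex of $U$ with probability exactly $k/|U|$.

### 2.2 Desiderata

The proofs of the main theorems use only the following four properties. In (d1) and (d2), $U$ is safe and $m=|U|\ge m_0$.

**(d1) Regularity of the scaling (Proposition 4.3).** The minimizer $z^U$ exists and is unique, and $cm^{1-k}\le x_e^U\le Cm^{1-k}$. The weights can be computed to relative error $1/n$ in polynomial time.

**(d2) Summable one-step error (Proposition 4.4).** For $e\in H(U)$, let
$$\Delta(U,e):=\mathcal F(U\setminus e)-\mathcal F(U)-\log x^U_e.$$
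Then
$$|\Delta(U,e)|\le\frac Cm,\qquad \Big|\sum_{e}\frac{kx_e^U}{m}\,\Delta(U,e)\Big|\le Cm^{-3/2}.$$
Also, $\mathcal F(V\setminus A)\ge\mathcal F(V)-O(\log n)$ for every set $A$ of bounded size.

**(d3) Survival (Proposition 5.1).** The algorithmic process survives with probability at least $3/4$. So does the ideal process, for every $M$.

**(d4) Completion (Proposition 6.3).** Fix $\eta>0$ and $r$, and suppose $Z(G)>0$. There are sets $A,X\subseteq V$ with $|A|=O_{\eta,r}(1)$ and $|X|\le\eta n$ and the following property. Suppose a tiling inside $V\setminus A$ misses at most $r$ vertices of $V\setminus A$, none of them in $X$. Then it extends to an $F$-factor by adding copies that all meet $A$.

### 2.3 Algorithm

Let $s(M)$ be the survival probability of the ideal process for $M$ started at $V$. The surviving runs produce $M$ with a bias $s(M)$, which step 4 removes.

> **Algorithm 2** (one weighted run)
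> 1. Run the algorithmic process from $V$. In place of $x^U$, use rational weights $\tilde x^U=(1+O(1/n))x^U$ of total weight $|U|/k$.
> 2. If the run is aborted or $Z(U_{\rm end})=0$, return $W=Y=0$.
> 3. Add a uniform factor of $U_{\rm end}$ to the deleted copies to obtain $M$. Set $W=Z(U_{\rm end})\prod 1/\tilde x^U_e$, where the product is over the steps.
> 4. Simulate the ideal process for $M$ until a simulation survives, and let $N$ be the number of attempts. If the first $n^2$ attempts fail, compute $s(M)$ by enumeration and set $N=n^2+1/s(M)$.
> 5. Return $M$ and $Y=WN$.

The sampler repeats Algorithm 2 and accepts $M$ with probability $Y/Y_{\max}$, where $Y_{\max}$ is chosen in §3.3. The counting algorithm averages $Y$.

## 3. Quantitative analysis of the weights

### 3.1 Jarzynski's identity for surviving runs

**Lemma 3.1.** *For every $F$-factor $M_0$,*
$$\mathbb E\big[W\mathbf 1\{M=M_0\}\big]=s(M_0),\qquad \mathbb E\big[Y\mathbf 1\{M=M_0\}\big]=1.$$
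*The same holds if the exact weights $x^U$ are used. Moreover $Y\le(n^2+2)W$.*

*Proof.* Put $R=(n/k)!/(m_0/k)!$. A given surviving sequence of deletions, followed by a given factor of $U_{\rm end}$, has probability
$$\frac1{Z(U_{\rm end})}\prod\frac{k\tilde x_e^U}{|U|}=\frac1{RW}.$$
There are $R$ ordered ways to delete all but $m_0/k$ members of $M_0$, and $s(M_0)R$ of them survive. This proves the first identity.

The geometric distribution is memoryless, so $\mathbb E[N\mid M]=1/s(M)$. This gives the second identity. Finally, $N\le n^2+4/3$ by (d3). ∎

### 3.2 Size of the weights

**Lemma 3.2.** *Run the algorithmic process from $U_0$ with exact weights, and let $\Xi$ be the sum of $\Delta(U,e)$ over its steps. Then $|\Xi|\le C\log n$ and $\mathbb E\exp(\pm\Xi)\le C$. On surviving runs,*
$$\prod 1/x_e^U=\exp\big(\mathcal F(U_0)+\Xi+O(1)\big). \tag{3.1}$$

*Proof.* The first bound follows by summing $C/m$. By (d2), the conditional expectation of $\exp(\pm\Delta)$ at size $m$ is at most $1+Cm^{-3/2}$. The product of these bounds converges.

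Telescoping gives $\sum\log(1/x^U_e)=\mathcal F(U_0)-\mathcal F(U_{\rm end})+\Xi$. The set $U_{\rm end}$ is safe and has bounded size, so $\mathcal F(U_{\rm end})=O(1)$ by (d1). ∎

### 3.3 Proofs of the main theorems

*Proof of Theorem 1.2.* We use exact weights throughout.

*Upper bound.* Lemma 3.1 and (d3) give $\frac34Z(G)\le\mathbb EW\le Z(G)$. Since $Z(U_{\rm end})=O(1)$, Lemma 3.2 gives $\mathbb EW\le C\exp\mathcal F(V)$.

*Lower bound above the Dirac threshold.* Here every safe set of size $m_0$ has a factor, provided $m_0$ is large. Let $\mathcal S$ be the survival event. By (3.1) and Cauchy–Schwarz,
$$\frac{Z(G)}{\exp\mathcal F(V)}\ge c\,\mathbb E[\mathbf 1_{\mathcal S}\exp\Xi]\ge\frac{c\,\mathbb P(\mathcal S)^2}{\mathbb E\exp(-\Xi)}\ge c'.$$

*Lower bound in general.* Apply (d4) with $r=m_0+k$ and $\eta=1/(8r)$. The set $V'=V\setminus A$ is $\delta_3$-dense, so we may run the algorithmic process from it.

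A given vertex belongs to the final set of a surviving run with probability at most $r/|V'|$. So with probability at least $3/4-r\eta n/|V'|\ge1/2$, the run survives and its final set avoids $X$. Call the tilings produced by such runs *good*.

Let $T$ be the number of steps in a surviving run. The product of $|U|/k$ over the steps is at least $T!$, and a tiling has at most $T!$ orderings. By Lemma 3.2, each good tiling is therefore produced with probability at most $n^C\exp(-\mathcal F(V'))$. Using (d2), the number of good tilings is at least
$$\tfrac12n^{-C}\exp\mathcal F(V')\ge n^{-C'}\exp\mathcal F(V).$$
By (d4), each good tiling extends to a factor. It can be recovered from that factor as the set of copies that avoid $A$, so different good tilings give different factors. ∎

*Proof of Theorem 1.1.* Rounding the weights changes $W$ by a bounded factor on each run. By Lemmas 3.1 and 3.2, there is a constant $C_1$ such that $Y\le n^{C_1}\exp\mathcal F(V)$ always. Compute a rational $Y_{\max}$ between this bound and twice it.

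One run takes expected polynomial time. Indeed, the enumeration in step 4 costs $n!\,\mathrm{poly}(n)$ and is needed with probability at most $4^{-n^2}$.

*Sampling.* By Lemma 3.1, a run produces and accepts any given factor with probability exactly $1/Y_{\max}$. The output is therefore uniform. If $Z(G)>0$, Theorem 1.2 shows that the expected number of runs is $Y_{\max}/Z(G)\le n^{C}$.

*Counting.* If $Z(G)=0$, then $Y=0$ always. Otherwise $\mathbb EY=Z(G)$ and $\mathbb EY^2\le Y_{\max}Z(G)\le n^CZ(G)^2$. By Chebyshev's inequality, the average of $\lceil8n^C/\xi^2\rceil$ runs has relative error at most $\xi$ with probability at least $7/8$. Stop the computation at eight times the bound on its expected running time. ∎

## 4. Regularity of the free energy on the safe set

In this section $U$ is $\delta_1$-dense and $m=|U|$ exceeds a large constant. The constants here and in §5 do not depend on $m_0$.

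### 4.1 Coercivity from random samples

Call a tuple of $s$ vertices *flexible* if its entries are distinct and every $s-1$ of them induce an $\ell$-graph with a perfect fractional tiling. By averaging, all $s$ entries then do so as well.

**Lemma 4.1.** *There is $\theta\in(0,1/6]$ such that the following holds for every $\eta>0$, all large $s$, and all $m$ large in terms of $s$. Let $p$ be a probability vector on $U$ with $(1-4\theta)/m\le p_v\le2/m$. Fix $v_1\in U$, and draw $v_2,\dots,v_s$ independently from $p$. Then $(v_1,\dots,v_s)$ is flexible with probability at least $1-\eta$.*

*Proof.* Put $\delta_0=(\delta^*+\delta_1)/2$, and choose $\theta$ so that $\delta_1(1-4\theta)^\ell>\delta_0$. Fix $d$ positions, and condition on distinct values for their entries. Any $\ell-d$ further positions, not including the first, complete these entries to an edge with probability at least $\delta_1(1-4\theta)^\ell-O(1/m)$.

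The proportion of $(\ell-d)$-sets of positions that do so changes by $O(1/s)$ when one entry changes. By McDiarmid's inequality, it is at least $\delta_0$ except with probability $\exp(-cs)$. So the entries are distinct and form a $\delta_0$-dense set, except with probability $s^d\exp(-cs)+O(s^2/m)$. Deleting one entry lowers the density by $O(1/s)$, and $\delta_0>\delta^*$. ∎

**Lemma 4.2** (Coercivity). *There is a constant $K\ge3$ such that, for every $y\in\mathbb R^U$,*
$$y(U)+\theta\|y\|_1\le Km^{1-k}\sum_{e\in H(U)}y(e)_+. \tag{4.1}$$
*In particular, each vertex of $U$ lies in at least $m^{k-1}/K$ copies.*

*Proof.* Put $b_v=1+2\theta\,\mathrm{sign}(y_v)$ and $p=b/\|b\|_1$. Take $s$ from Lemma 4.1 with $\eta=\theta/2$, and draw $v_1,\dots,v_s$ independently from $p$. If the tuple is flexible, a perfect fractional tiling $x$ of it gives
$$\sum_iy_{v_i}=\sum_ex_e\,y(e)\le\sum_{e\subseteq\{v_1,\dots,v_s\}}y(e)_+.$$

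Take expectations on the event of flexibility. By symmetry, the left side has expectation $s\sum_vp_vy_v(1-\eta_v)$ with $0\le\eta_v\le\theta/2$. This is at least $s\,(y(U)+\theta\|y\|_1)/\|b\|_1$. The right side has expectation at most $(2s/m)^k\sum_ey(e)_+$. Since $\|b\|_1\le2m$, this proves (4.1).

For the last claim, let $y$ be the indicator of a vertex. ∎

### 4.2 Bounded scalings and strong convexity

**Proposition 4.3.** *The function $\Psi_U$ has a unique minimizer, and*
$$z_v^U=-(1-1/k)\log m+O(1)$$
*uniformly in $v$. Its Hessian $\Sigma:=\sum_ex_e^U\mathbf 1_e\mathbf 1_e^{\mathsf T}$ satisfies $cI\preceq\Sigma\preceq kI$. The matrix $P:=\Sigma-I$ has zero diagonal and entries in $[0,C/m]$. In particular, (d1) holds.*

*Proof.* Substitute $z_v=y_v-(1-1/k)\log m$. Up to an additive constant, $\Psi_U$ becomes
$$\psi(y)=m^{1-k}\sum_e\exp y(e)-y(U).$$

*An $\ell_1$ bound.* We have $\exp t\ge Kt_+-K\log K$ for all real $t$. So (4.1) gives $\psi(y)\ge\theta\|y\|_1-mK\log K$. As $\psi(0)\le m$, a minimizer $y$ exists and satisfies $\|y\|_1\le Cm$.

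*An $\ell_\infty$ bound.* Stationarity at $v$ reads
$$1=\exp(y_v)\,m^{1-k}\sum_{e\ni v}\exp y(e\setminus v).$$
The sum has at least $m^{k-1}/K$ terms. The average of $|y(e\setminus v)|$ over them is at most $Kk!\,\|y\|_1/m\le C$. Jensen's inequality gives $y_v\le C$ for all $v$. Inserting this bound into the same equation gives $y_v\ge-C$.

Thus $x_e^U=\Theta(m^{1-k})$, and the claims about $P$ follow. The matrix $\Sigma$ is nonnegative with row sums $k$, so $\Sigma\preceq kI$.

*The least eigenvalue.* Suppose $\Sigma w=\lambda w$ with $\|w\|_2=1$ and $\lambda\le1/2$. Then $(1-\lambda)w=-Pw$, so $\|w\|_\infty\le C\|w\|_1/m$. Since $1\le\|w\|_\infty\|w\|_1$, we get $\|w\|_1\ge c\sqrt m$. On the other hand, adding (4.1) for $w$ and for $-w$ gives
$$2\theta\|w\|_1\le C\sum_ex_e^U|w(e)|\le C\sqrt{m/k}\,\sqrt\lambda.$$
Hence $\lambda\ge c$. By convexity, the minimizer is unique.

*Computation.* On any box $\|y\|_\infty\le C$, the Hessian of $\psi$ is within constant factors of $\Sigma$. Projected gradient descent on such a box reaches accuracy $n^{-2}$ in $O(\log n)$ iterations. ∎

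### 4.3 The cost of a deletion

**Proposition 4.4.** *Fix $a$. Let $U$ be safe, with $m$ large in terms of $a$, and let $A\subseteq U$ have size at most $a$. Then*
$$\mathcal F(U\setminus A)=\mathcal F(U)+z^U(A)+\tfrac12\mathbf 1_A^{\mathsf T}(I-\Sigma^{-1})\mathbf 1_A+O_a(m^{-3/2}), \tag{4.2}$$
*and the entries of $I-\Sigma^{-1}$ are $O(1/m)$. Consequently (d2) holds.*

*Proof.* Put $U'=U\setminus A$, $z=z^U$, $x=x^U$ and $u=P\mathbf 1_A$. The set $U'$ is $\delta_1$-dense, so Proposition 4.3 applies to it as well. The entries of $u$ are $O(1/m)$. The copies containing three given vertices have total weight $O(m^{-2})$.

*The old scaling on the new set.* By inclusion–exclusion, the copies meeting $A$ have total weight $|A|-\frac12\mathbf 1_A^{\mathsf T}P\mathbf 1_A+O(m^{-2})$. Hence
$$\Psi_{U'}(z)=\mathcal F(U)+z(A)+\tfrac12\mathbf 1_A^{\mathsf T}P\mathbf 1_A+O(m^{-2}). \tag{4.3}$$
The gradient of $\Psi_{U'}$ at $z$ has entries $-u_v+O(m^{-2})$, so its norm is $O(m^{-1/2})$. By Proposition 4.3, $z$ and $z^{U'}$ differ by $O(1)$ in each coordinate, and $\Psi_{U'}$ is uniformly strongly convex between them. Therefore $\|z^{U'}-z\|_2=O(m^{-1/2})$ on $U'$.

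*Re-optimizing.* Let $h$ be supported on $U'$ with $\|h\|_2=O(m^{-1/2})$. Taylor expansion gives
$$\Psi_{U'}(z+h)-\Psi_{U'}(z)=-\langle u,h\rangle+\tfrac12h^{\mathsf T}\Sigma h+O(m^{-3/2}). \tag{4.4}$$
Here the cubic remainder is at most $C\|h\|_\infty\,h^{\mathsf T}\Sigma h$. The copies meeting $A$ contribute only $O(\|h\|_2^2/m)$ to $h^{\mathsf T}\Sigma h$.

Over all of $\mathbb R^U$, the quadratic in (4.4) has minimum $-\frac12u^{\mathsf T}\Sigma^{-1}u$, attained at $h^\circ=\Sigma^{-1}u$. We have $\|h^\circ\|_2=O(m^{-1/2})$. The identity $h^\circ=u-Ph^\circ$ then shows that its entries are $O(1/m)$. Setting the entries on $A$ to zero raises the quadratic by $O(m^{-2})$. It follows that
$$\mathcal F(U')=\Psi_{U'}(z)-\tfrac12u^{\mathsf T}\Sigma^{-1}u+O(m^{-3/2}).$$
Combine this with (4.3) and the identity $P-P\Sigma^{-1}P=I-\Sigma^{-1}$ to obtain (4.2). The columns of $P$ have norm $O(m^{-1/2})$, so the same identity gives the entrywise bound.

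*The mean error.* Take $A=e$, so that $z(A)=\log x_e$. Then (4.2) gives $|\Delta(U,e)|\le C/m$. Averaging the quadratic term over $e$ gives
$$\sum_e\frac{kx_e}{2m}\mathbf 1_e^{\mathsf T}(I-\Sigma^{-1})\mathbf 1_e=\frac k{2m}\operatorname{tr}\big[(I-\Sigma^{-1})\Sigma\big]=\frac k{2m}\operatorname{tr}P=0.$$
The last part of (d2) follows from (4.2) and $z^V(A)=-O(|A|\log n)$. ∎

## 5. Survival of the ideal and algorithmic processes

**Proposition 5.1.** *If $m_0$ is a large enough constant, then (d3) holds.*

*Proof.* Write $n_0=|U_0|$, and fix a $d$-set $S\subseteq U_0$. While $S\subseteq U$, let
$$\rho(U):=\deg_{G[U]}(S)\Big/\binom{|U|-d}{\ell-d}.$$
For the algorithmic process put $d'=d$. For the ideal process let $d'$ be the number of members of $M$ that meet $S$. In either case, $O(n_0^{d'})$ sets $S$ have a given value of $d'$.

*One step.* Consider a step from a safe set of size $m$. The deleted copy avoids $S$ with probability at most $1-d'k/m+C/m^2$. For the ideal process the probability is exactly $1-d'k/m$. For the algorithmic process we use inclusion–exclusion, since two given vertices are deleted together with probability $O(m^{-2})$.

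Condition on the deleted copy avoiding $S$. Each other vertex is then deleted with probability at most $k/m+C/m^2$. So each edge containing $S$ is destroyed with probability at most $(\ell-d)k/m+C/m^2$. The denominator of $\rho$ is multiplied by $1-(\ell-d)k/m+O(m^{-2})$. Thus $\rho$ decreases by at most $C/m^2$ in expectation, and it always changes by $O(1/m)$.

Let $U'$ be the next set. Hoeffding's lemma gives, for $\lambda\ge0$,
$$\mathbb E\big[\mathbf 1\{S\subseteq U'\}\exp\big(\lambda(\rho(U)-\rho(U'))\big)\,\big|\,\text{past}\big]\le\exp\Big(-\frac{d'k}m+\frac{C(1+\lambda+\lambda^2)}{m^2}\Big).$$

*Many steps.* Multiply these bounds down to size $j$, and apply Markov's inequality. The probability of reaching size $j$ with $S$ intact and $\rho<\delta_2$ is at most
$$C(j/n_0)^{d'}\exp\big(-\lambda(\delta_3-\delta_2)+C(1+\lambda+\lambda^2)/j\big).$$
Take $\lambda$ to be a small constant multiple of $j$, and sum over $S$. The process is aborted at size $j$ with probability at most $Cj^d\exp(-cj)$. The sum over $j\ge m_0$ is below $1/4$ when $m_0$ is large. ∎

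## 6. Completing a nearly perfect tiling

We use the following result.

**Theorem 6.1** (Erdős [Erd64]). *Fix $s$, $t$ and $\gamma>0$. For large $n$, every subset of $V^s$ with at least $\gamma n^s$ elements contains a product $B_1\times\dots\times B_s$ with all $|B_i|=t$.*

### 6.1 An absorbing block with group labels

For a map $\chi$ from $V$ to an abelian group, $\chi(S)$ denotes the sum of its values on $S$.

**Lemma 6.2.** *For every small $\eta>0$ there is a constant $g$ such that the following holds for every fixed $b$ and large $n$. There are a partition $V=B\cup Q\cup X$ with $|B|=O_{\eta,b}(1)$ and $|X|\le\eta n$, an abelian group $\Gamma$ of order at most $g$, and a map $\chi:V\to\Gamma$, with these properties.*

- *(a) Let $S\subseteq B\cup Q$ satisfy $|B\setminus S|\le b$, $|S\cap Q|\le b$ and $\chi(S)=0$. Then $G[S]$ has an $F$-factor whose copies all meet $B$.*
- *(b) Every $v\in X$ lies in $\Omega(n^{k-1})$ copies $e$ with $\chi(e)=0$ and $e\setminus v\subseteq Q$.*

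*Proof.* Say that an $s$-tuple *serves* a vertex $v$ if $v$ and some $k-1$ entries of the tuple span a copy of $F$. By Lemma 4.2, $k-1$ independent uniform vertices span a copy with $v$ with probability at least $1/(Kk)$.

Using this and Lemma 4.1, choose $s$ so that a uniform element of $V^s$ has the following two properties.

- It is flexible with probability at least $1-\eta/4$.
- For each fixed $v$, it serves $v$ with probability at least $1-\eta/4$.

Let $t$ be large in terms of $s$ and $b$.

*Choosing the block.* The *pattern* of a tuple is the $k$-graph on $[s]$ that records which sets of entries span a copy of $F$. There are boundedly many patterns. Apply Theorem 6.1 repeatedly to the flexible tuples of each pattern. This gives disjoint products $B_1\times\dots\times B_s$ with $|B_i|=t$ that cover at least half of $V^s$, each consisting of flexible tuples of a single pattern.

In one of these products, an average tuple fails to serve at most $\eta n/2$ vertices. Fix this product, and let $\mathcal T$ be its pattern. The sets $B_i$ are disjoint, because flexible tuples have distinct entries. Put $B=\bigcup_iB_i$.

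Split $B$ at random into $t$ disjoint tuples from the product, called *rows*. For some outcome, an average row fails to serve at most $\eta n/2$ vertices. Let $Q$ be the set of vertices outside $B$ that are served by at least half the rows, and let $X=V\setminus(B\cup Q)$. Markov's inequality gives $|X|\le\eta n$.

By pigeonhole, each $v\in Q$ has a $(k-1)$-set $I(v)\subseteq[s]$ such that $v$ spans a copy with the $I(v)$-entries of at least $t/(2s^k)$ rows.

*The group.* Let $L\subseteq\mathbb Z^s$ be the lattice generated by the vectors $\mathbf 1_f$ for $f\in\mathcal T$. By flexibility, the cone generated by these vectors contains $\mathbf 1-\mathbf 1_{\{i\}}$ for every $i$. These $s$ vectors form a basis of $\mathbb R^s$ with sum $(s-1)\mathbf 1$, which has two consequences.

- The group $\Gamma:=\mathbb Z^s/L$ is finite. Its order is at most some $g$ depending only on $s$.
- The vector $\mathbf 1$ is interior to the cone. So $\mathbf 1=\sum_{f\in\mathcal T}a_f\mathbf 1_f$ with all $a_f>0$.

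Define $\chi(v)=\mathbf 1_{\{i\}}+L$ for $v\in B_i$, and $\chi(v)=-\mathbf 1_{I(v)}+L$ for $v\in Q$.

*Part (b).* A vertex $v\in X$ lies in at least $n^{k-1}/K$ copies. At most $k!(\eta n+st)n^{k-2}$ of them contain another vertex outside $Q$, and this is less than half when $\eta$ is small. Among the others, at least $n^{k-1}/(2Kg)$ share one value of $\chi(e\setminus v)$. Define $\chi(v)$ to be the negative of this value.

*Part (a).* Cover each $v\in S\cap Q$ by a copy that uses the $I(v)$-entries of a row contained in $S$, with a different row for each $v$. This is possible because $t/(2s^k)>2b$. Each of these copies has label zero.

Let $w_i$ be the number of uncovered vertices of $S\cap B_i$. Then $w\in L$ and $t-2b\le w_i\le t$. The vector $w-\sum_f\lfloor ta_f\rfloor\mathbf 1_f$ lies in $L$, and its entries are bounded independently of $t$. So it is an integer combination of the $\mathbf 1_f$ with coefficients bounded independently of $t$.

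For large $t$, it follows that $w$ is a *nonnegative* integer combination of the $\mathbf 1_f$. For $f\in\mathcal T$, any choice of one vertex from each $B_i$ with $i\in f$ spans a copy. Hence the uncovered vertices can be tiled. One value of $t$ works for all the finitely many patterns. ∎

### 6.2 Removing the divisibility obstruction

**Proposition 6.3.** *Desideratum (d4) holds.*

*Proof.* We may assume $\eta$ is small. Apply Lemma 6.2 with $b=r+2k^3g^3$, and let $M_0$ be an $F$-factor of $G$. Call $\chi(e)$ the *type* of a copy $e$.

*Eliminating rare types.* Start with $M_1=\varnothing$, and always write $V_0=V\setminus V(M_1)$. Suppose some type occurs in $H(V_0)$ but does not have $kg^2$ disjoint copies there. Take a maximal disjoint family of copies of this type in $V_0$. Add to $M_1$ every member of $M_0$ that meets the family. The type then no longer occurs in $H(V_0)$.

After at most $g$ rounds we have $|M_1|\le k^2g^3$, and every type that occurs in $H(V_0)$ has $kg^2$ disjoint copies there. Let $\Gamma_0$ be the subgroup generated by these types. Since $M_0\setminus M_1$ tiles $V_0$, we have $\chi(V_0)\in\Gamma_0$.

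*Reserving copies.* Greedily choose a tiling $M_2$ inside $V_0$ that has $g$ copies of each occurring type. For each $v\in X\cap V(M_2)$, use Lemma 6.2(b) to choose a copy $e_v\ni v$ of type zero with $e_v\setminus v\subseteq Q$. Choose the sets $e_v\setminus v$ to be disjoint from each other and from $V(M_1)\cup V(M_2)$. Put
$$A=B\cup V(M_1)\cup V(M_2)\cup\bigcup_ve_v.$$

*Extending a tiling.* Let $M'$ be a tiling as in (d4). Its copies lie in $V_0$, so $\gamma:=\chi(V_0)-\chi(V(M'))$ belongs to $\Gamma_0$. Thus $\gamma$ is a sum of occurring types, each used fewer than $g$ times. Choose $M_3\subseteq M_2$ with $\chi(V(M_3))=\gamma$.

Add to $M'$ the tilings $M_1$ and $M_3$, and the copies $e_v$ for $v\in X\cap V(M_2\setminus M_3)$. All these copies are disjoint and meet $A$.

The set $S$ of uncovered vertices has $\chi(S)=0$ and avoids $X$. It misses at most $k^3g^3+kg^2\le b$ vertices of $B$. It contains at most $r+k^2g^2\le b$ vertices of $Q$. Lemma 6.2(a) completes the factor. ∎

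**Remark 6.4.** The polynomial factor in Theorem 1.2 cannot be removed in general. For $k\ge3$, take a set $S$ of odd size close to $n/2$. Let $G$ consist of all $k$-sets that meet $S$ in an even number of vertices, together with one $k$-set $e$ that meets it in an odd number. The minimum codegree is $n/2-O(1)$, and every perfect matching uses $e$. The upper bound of Theorem 1.2 for $V\setminus e$, together with (4.2), gives $Z(G)=O(n^{1-k})\exp\mathcal F(V)$.
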